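\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\area}{\operatorname{area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\rs}{\mathbin{\llcorner}}

\title{\large\bf Stable singularities in Plateau's problem for Finsler area}
\author{Claude}
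\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that generic regularity fails for two-dimensional surfaces of least Busemann--Hausdorff area in high codimension. There is a nonempty open set of Finsler metrics and boundary curves for which every solution of Plateau's problem, among disks or among integral currents, has an interior point at which no blow-up is a cone. This set contains real analytic norms and curves. The proof constructs a calibrated spiral in a Minkowski space and shows that nearby minimizers follow it through all scales.

\medskip
\centerline{Mathematics Subject Classification: 49Q05, 49Q15, 49N60, 53B40, 53C38}
\end{abstract}

\section{Introduction}

Plateau's problem asks for a surface of least area spanning a Jordan curve $\Gamma\subset\R^n$. Classically one minimizes in the class $\cC(\Gamma)$ of maps in $W^{1,2}(B,\R^n)$, $B$ the unit disk, whose trace is a continuous, weakly monotonic parametrization of $\Gamma$. For Euclidean area the conformally parametrized minimizers are harmonic, and hence branched immersions. Two-dimensional area minimizing currents have unique tangent cones \cite{W1} and are branched immersions in the interior as well \cite{Ch}. Even the branch points are accidental. They disappear for generic curves in $\R^n$, $n\ge4$ \cite{BT}, and for minimizing cycles in generic Riemannian metrics \cite{W2}. Failure of generic regularity in Riemannian geometry is a matter of higher dimensions; see \cite{Liu}.

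Much less is known for Finsler area. Overath and von der Mosel \cite{OM} solved Plateau's problem in Finsler $3$-space by means of the theory of Cartan functionals \cite{HM}. Pistre and von der Mosel \cite{PM} extended this to all codimensions, using the convexity theorem of Burago and Ivanov \cite{BI}, and Lytchak and Wenger \cite{LW} treated metric spaces. These solutions are H\"older continuous. Higher regularity was obtained in \cite{OM} for metrics close to the Euclidean one, and the general case was left open. We show here that in high codimension the classical regularity theory fails, and that it cannot be restored by perturbing the metric or the curve.

\medskip

A \emph{Finsler metric} on $\R^n$ is a function $F(x,y)$ that is smooth and positive for $y\ne0$ and positively $1$-homogeneous in $y$, with $(F^2)_{yy}$ positive definite. It is \emph{reversible} if it is even in $y$, and a \emph{Minkowski metric} if it does not depend on $x$. Write $e_t=(\cos t,\sin t)$, and let $\av\cdot$ denote the mean value over $t\in[0,2\pi]$. The symbols $e_1,e_2$ are reserved for the standard basis of $\R^2$. The Busemann--Hausdorff area integrand of an injective linear map $L:\R^2\to\R^n$ is
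\begin{equation}\label{area}
\cA^F(x,L)=\frac{\pi}{|\{v\in\R^2:F(x,Lv)\le1\}|}=\av{F(x,Le_t)^{-2}}^{-1}.
\end{equation}
It depends only on $x$ and $Le_1\wedge Le_2$. Integration gives the \emph{Finsler area} $\area^F$ of a map or of an integral current; all currents below have compact support. By $\|F-F_0\|$ we mean the supremum over $x\in\R^n$, $|y|=1$, of all derivatives of $F-F_0$ of order at most four. A \emph{blow-up} of a set $S$ at $x_0$ is a local Hausdorff limit of $(S-x_0)/r_j$ with $r_j\to0$.

\begin{theorem}[Stable singularities]\label{main}
There are a dimension $n$, a reversible Minkowski metric $F_0$ on $\R^n$, a real analytic Jordan curve $\Gamma_0$, and $\eps_0>0$ with the following property. Let $F$ be any Finsler metric with $\|F-F_0\|<\eps_0$, and let $\Gamma$ be any curve that is $\eps_0$-close to $\Gamma_0$ in $C^2$.
\begin{enumerate}
\item[\rm(i)] Every $\area^F$-minimizing integral current with boundary $\Gamma$ is a Lipschitz graph $S$ of multiplicity one over a planar Jordan domain. The graph is smooth in the interior except at exactly one point $x_0$, and no blow-up of $S$ at $x_0$ is a cone.
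\item[\rm(ii)] The infimum of $\area^F$ in $\cC(\Gamma)$ equals the minimum among integral currents. Every conformally parametrized minimizer in $\cC(\Gamma)\cap C^0(\bar B,\R^n)$ has such a graph as its image. In particular, none of these minimizers is a branched immersion.
\end{enumerate}
\end{theorem}

The model for the singularity is an explicit surface. For a finite set $\mathscr M\subset\Z\times\frac12\Z$ containing $(0,\frac12)$ put
\begin{equation}\label{spiral}
\Sigma=\Big\{\big(|\zeta|^{1+i\alpha}(\zeta/|\zeta|)^{2\beta}\big)_{(\alpha,\beta)\in\mathscr M}:\ \zeta\in\C\setminus\{0\}\Big\}\cup\{0\}\ \subset\ \C^{\mathscr M}.
\end{equation}
This is a Lipschitz graph over the $\zeta$-plane. We write $\Sigma_1$ for its part over $|\zeta|\le1$, and $\Gamma_0=\partial\Sigma_1$.

\begin{theorem}[A calibrated spiral]\label{calib}
For a suitable set $\mathscr M$ containing $(1,\frac12)$ there are a reversible Minkowski metric $F_0$ on $\C^{\mathscr M}$ and a constant $2$-form $\omega$ such that $\omega\le\cA^{F_0}$, with equality exactly on the oriented tangent planes of $\Sigma\setminus\{0\}$. The disk $\Sigma_1$ is the only $\area^{F_0}$-minimizing integral current with boundary $\Gamma_0$.
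\end{theorem}

\noindent{\bf Remarks.}
1.\ Minimizers as in (i) and (ii) exist, by \cite{BI,Fe} and by \cite{PM}. The metric $F$ need not be reversible. Indeed, \eqref{area} does not change if $F$ is replaced by the harmonic symmetrization $F_{\rm sym}$ of \cite{OM}, given by $2F_{\rm sym}^{-2}(x,y)=F^{-2}(x,y)+F^{-2}(x,-y)$. This is a reversible Finsler metric close to $F_0$, so the general assumption (GA) of \cite{OM} holds. We may therefore take $F$ reversible in all proofs.

2.\ Real analytic Minkowski metrics and curves approximate $F_0$ and $\Gamma_0$. So Theorem \ref{main} applies to the two-dimensional Hausdorff measure of some real analytic, uniformly convex norms. Neither $F$ nor $\Gamma$ is required to have any symmetry.

3.\ The dimension $n$ is large and we do not estimate it. We prove nothing about $n=3$ or about the Holmes--Thompson area.

\medskip

The closest earlier result we know of is due to Guerra and Tione \cite{GT}, who found a smooth, strongly polyconvex integrand with a Lipschitz, non-$C^1$ minimizer $\R^2\to\R^6$. Building an integrand around an equivariant singular map is an older idea; see for instance \cite{SY}. Finsler areas, however, form a thin class of integrands. They are determined by a function on the unit sphere and not by a function on the Grassmannian, and it is the norm that has to be convex.

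Our construction starts from the flat cone of angle $4\pi$, for which we find a calibration that is strict only to fourth order. Uniform convexity requires strictness of second order. We gain it by making the intrinsic metric slightly non-Riemannian, and the gain is positive because the constant in Hardy's inequality is $\frac14$ and not $1$. For stability we let the curvature of the unit sphere transversal to the spiral vary strongly with the scale. A minimizer is then nearly rigid on one ring and cheap to modify on the next, so that its excess decays.

Several tools are borrowed. The auxiliary norm in Section \ref{s22} is a finite-dimensional version of the Lipschitz-free norm. Its smoothing is in the spirit of \cite{Gh}. The recursions between angular harmonics in Sections \ref{s22} and \ref{s41} are familiar from tomography \cite{ABK}. The decay argument is a form of hole filling \cite{Wi}.

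\medskip

The paper is organized as follows. In Section \ref{s2} we construct $F_0$ and $\omega$ from two propositions about functions on the cone. Section \ref{s3} completes the proof of Theorem \ref{calib} and proves Theorem \ref{main}. The calculations behind the two propositions are postponed to Section \ref{s4}.

\section{Existence of a calibrated spiral}\label{s2}

\subsection{Representing linear and bilinear forms on the spiral}

Let $q=(s,\theta)\in\R\times(\R/4\pi\Z)$, $r=e^s$ and $z=re^{i\theta}$, so that $q$ runs through the double cover of the punctured $z$-plane. Let $\T=(\R/2\pi\Z)\times(\R/4\pi\Z)$, and let $w=w(q)$ be the distance from $q$ to $0$ in $\T$. We denote by $\mathscr H$ the space of functions $e^s\kappa(q)$ with $\kappa\in C^\infty(\T)$. The symbol $\nabla$ always refers to the flat coordinate $z$, and
\[
D_t=e_t\cdot\nabla=e^{it}\partial+e^{-it}\bar\partial .
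\]
Gradients of elements of $\mathscr H$ are functions on $\T$. For $Y_{\alpha,\beta}=e^{(1+i\alpha)s+i\beta\theta}$ we have, with $\lambda=1+i\alpha$,
\begin{equation}\label{modes}
\partial Y_{\alpha,\beta}=\tfrac12(\lambda+\beta)e^{i\alpha s+i(\beta-1)\theta},\qquad
\bar\partial Y_{\alpha,\beta}=\tfrac12(\lambda-\beta)e^{i\alpha s+i(\beta+1)\theta}.
\end{equation}
Put
\[
\mathscr M(R)=\{(0,1)\}\cup\{(\alpha,\beta)\in\Z\times(\tfrac12+\Z):\ |\alpha|\le R,\ 0<\beta\le R\},
\]
and let $W(R)$ be spanned by the real and imaginary parts of the corresponding $Y_{\alpha,\beta}$. For large $R$ the modes with half-integer $\beta$ realize all jets of a given order at $q=0$. An \emph{$R$-profile} is a function $b=\sum_{\mathscr M(R)}c_{\alpha,\beta}\sin(\alpha s+\beta\theta)$ with real coefficients. For any smooth $b$ define
\begin{equation}\label{HN}
H[b]=e^s(b_\theta,\ b-b_s),\qquad
\cN[b]=\nabla\cdot H[b]=2\cos\theta\;b_\theta+\sin\theta\,(b-b_{ss}-b_{\theta\theta}).
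\end{equation}
If $b$ is odd, then $\cN[b]$ is even.

The next two propositions are proved in Section \ref{s4}. In both of them $R_1$ is a fixed large number, and the families of functions are smooth and change sign under $t\mapsto t+\pi$.

\begin{proposition}\label{P1}
There are an $R_1$-profile $b_1$ and a family $k_t\in W(R_1)$ such that
\[
2\av{e_tk_t}=H[b_1],\qquad |\nabla k_t|\le Cw^3,\qquad D_tk_t\le-cw^4\quad\text{on }\T,
\]
with constants $c,C>0$.
\end{proposition}

It follows that $\cN[b_1]=2\av{D_tk_t}\le-2cw^4$, and that the even function $\cN[b_1]$ is $O(w^4)$.

Given a smooth $\pi$-periodic function $u$ with $\av u=0$, let $N(t)=c_\eps e^{\eps u(t)}$, where $c_\eps$ is chosen so that $\av{N^{-2}}=1$. For small $\eps>0$ the formula $N_q(e_t)=N(t-\theta)$ defines a uniformly convex norm $N_q$ on $\R^2$. We denote its dual by $N_q^*$.

\begin{proposition}\label{P2}
For a suitable $u$ there are $R_1$-profiles $b^\eps$ and families $h^\eps_t\in W(R_1)$, smooth in $\eps$, with $b^0=\sin\theta$ and $h_t^0=e_t\cdot z$, such that for small $\eps$
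\[
2\av{N^{-3}e_th^\eps_t}=H[b^\eps],\qquad \nabla h_t^\eps(0)=dN_0(e_t),\qquad
N_q^*(\nabla h_t^\eps(q))\le1-c\eps^2w^2+C\eps w^4 .
\]
\end{proposition}

We turn to the ambient space. For $R\ge R_1$, to be chosen below, let $\mathscr M=\mathscr M(R)\cup\{(0,2)\}$ and $V=\C^{\mathscr M}$. Then $X=(Y_{\alpha,\beta})_{\mathscr M}$ parametrizes $\Sigma\setminus\{0\}$, with $\zeta=Y_{0,1/2}$. We identify a linear form on $V$ with its composition with $X$. In particular $z=Y_{0,1}$ is a linear map $V\to\R^2$. The seminorm $|\cdot|_1$ is the Euclidean norm of the components in $\mathscr M(R_1)$.

Let $L_q=\nabla X(q)$ and $K=\{L_q:q\in\T\}$; we also write $K$ for the corresponding set of oriented planes. Note that $z\circ L_q=\Id$. The torus acts isometrically on $V$ by $g_q=\operatorname{diag}(e^{i\alpha s+i\beta\theta})$, and $L_q=g_qL_0\mathcal R_{-\theta}$, where $\mathcal R_\theta$ is the rotation by $\theta$.

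A profile $b$ defines the invariant $2$-form $\omega_b=\sum c_{\alpha,\beta}\,d\re Y_{\alpha,\beta}\wedge d\im Y_{\alpha,\beta}$. It satisfies $\omega_b(X(q'),X(q))=e^{s+s'}b(q-q')$. For any $2$-form $\omega$ write
\[
\omega(L)=\omega(Le_1,Le_2),\qquad \omega[L,L']=\omega(Le_1,L'e_2)+\omega(L'e_1,Le_2).
\]
Differentiating in $q'$ and $q$ gives
\begin{equation}\label{pair}
\omega_b[L_0,L]=H^1[b](Le_1)+H^2[b](Le_2),\qquad \omega_b[L_{q'},L_q]=\cN[b](q-q').
\end{equation}

Let $\cT_j$ be the span of the $q$-derivatives of $L_q$ at $q=0$ of orders $1,\dots,j$. Thus $\cT_1=T_{L_0}K$.

\begin{lemma}\label{div}
Let $j\in\{1,2\}$. For each $t$ the map $J\mapsto Je_t$ is injective on $\cT_j$. A linear map $\Lambda$ with $\Lambda e_t\in\cT_je_t$ for all $t$ belongs to $\cT_j$. Both statements remain true if only the components in $\mathscr M(R_1)$ are considered.
\end{lemma}

\begin{proof}
The elements of $\cT_je_t$ are the functionals $k\mapsto P(\nabla)D_tk(0)$, where $P$ is a polynomial of degree at most $j$ without constant term. Since $W(R_1)$ realizes all $3$-jets, the functional determines $P$. This proves the first claim.

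Let $\Lambda e_1,\Lambda e_2$ correspond to $P_1,P_2$. The hypothesis says that $\cos t\;\xi_1P_1(\xi)+\sin t\;\xi_2P_2(\xi)$ is divisible by $e_t\cdot\xi$. Taking $e_t\perp\xi$ gives $P_1=P_2$.
\end{proof}

In particular $q\mapsto L_q$ is an immersion. By \eqref{pair} for $b_1$ it is an embedding of $\T$, even with respect to $|\cdot|_1$.

\subsection{The calibration inequality}\label{s22}

For $0<\eps\ll\delta\ll1$ put
\[
\omega^\eps=\omega_{b^\eps},\qquad \omega_1=\omega_{b_1},\qquad \omega=\omega^\eps+\delta\omega_1,\qquad h_t=h_t^\eps+\delta N(t)^3k_t .
\]
By \eqref{pair},
\begin{equation}\label{first}
\omega[L_0,L]=2\av{N^{-3}h_t(Le_t)}.
\end{equation}
The covector $\nabla h_t^\eps(q)$ is a positive multiple of $dN_q(\xi^*)$ for a unit vector $\xi^*$. We have $|\xi^*-e_t|\le C\eps w$, because $\xi^*=e_t$ if $\eps=0$ or $q=0$. Proposition \ref{P2} and the uniform convexity of $N_q$ therefore give, for $|\xi|=1$,
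\begin{equation}\label{def1}
N_q(\xi)-\nabla h^\eps_t(q)\cdot\xi\ \ge\ c\,(\eps^2w^2+|\xi-e_t|^2)-C\eps w^4 .
\end{equation}
Adding Proposition \ref{P1}, we obtain with a smaller $c$
\begin{equation}\label{def2}
N_q(\xi)-\nabla h_t(q)\cdot\xi\ \ge\ c\,(\eps^2w^2+\delta w^4+|\xi-e_t|^2).
\end{equation}

Let $U=\{L_q\xi:N_q(\xi)=1\}$. This set is symmetric and spans $V$. Let $F_*$ be the norm whose unit ball is the convex hull of $U$. The left side of \eqref{def2} is nonnegative and vanishes at $(q,\xi)=(0,e_t)$. Hence $F_*(L_0e_t)=h_t(L_0e_t)=N(t)$, and by invariance $\cA^{F_*}=\omega=1$ on $K$.

\begin{proposition}\label{ineq}
If $R$ is large, then $\delta$ is small, and then $\eps$ is small, we have $\omega<\cA^{F_*}$ on every oriented plane not in $K$.
\end{proposition}

\begin{proof}
Suppose that $\omega(L)\ge\cA^{F_*}(L)>0$. For fixed $R$ the norms $F_*$ are uniformly equivalent to the Euclidean norm, and $\omega$ differs by $O(\delta)$ from the area form of the $z$-plane. So we may reparametrize the plane to have $z\circ L=\Id$, and then $L$ is bounded. Now $\cA^{F_*}(L)\le1+O(\delta)$, while $F_*(Le_t)\ge1-O(\eps)$. As the function $\varrho(t)=F_*(Le_t)/N(t)$ is uniformly Lipschitz, it tends to $1$ uniformly as $\delta\to0$.

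Using the torus action, assume that $q=0$ minimizes $|L-L_q|_1$. Put $\Lambda=L-L_0$. By Carath\'eodory's theorem there are positive measures $\mu_t$ on $\T\times\mathbb S^1$, measurable in $t$, with
\[
Le_t=\int L_q\xi\,d\mu_t(q,\xi),\qquad F_*(Le_t)=\int N_q(\xi)\,d\mu_t .
\]
Then $\int\xi\,d\mu_t=e_t$, and the mass of $\mu_t$ lies in $[1,2]$. Put
\[
\bar\mu=\av{\mu_t},\qquad I_j=\int w^j\,d\bar\mu,\qquad \Theta=\Big\langle\int|\xi-e_t|^2d\mu_t\Big\rangle .
\]
Below, $c$ and $C$ do not depend on $R,\delta,\eps$.

\smallskip
\emph{Step 1: the size of $\Lambda$.} Expand $L_q$ at $q=0$ in the formula $\Lambda e_t=\int(L_q-L_0)\xi\,d\mu_t$. This gives
\[
\av{|\Lambda e_t-J_te_t|_1}\le CE,\qquad E:=I_3+(I_2\Theta)^{1/2}.
\]
Here $J_t=(m_t\cdot\partial_q+\frac12M_t\cdot\partial_q^2)L_q|_{q=0}\in\cT_2$, and $m_t$, $M_t\ge0$ are the first and second moments of $\mu_t$ in $q$. By Lemma \ref{div} and finite dimensionality there is $J\in\cT_2$ with $|\Lambda-J|_1+\av{|J_t-J|_1}\le CE$. Thus $\bar J=\av{J_t}$ satisfies $|\Lambda-\bar J|_1\le CE$. By the choice of the base point, $\Lambda$ is orthogonal to $\cT_1$ with respect to $|\cdot|_1$. Consequently
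\begin{equation}\label{Lam}
|\Lambda|_1+|\bar J|_1\le C(I_2+E)\le C(I_2+\Theta).
\end{equation}

\emph{Step 2: for large $R$ we have}
\begin{equation}\label{om1}
\omega_1(L)\le-cI_4+C_R\Theta .
\end{equation}
First let $I_4$ be small. Since $\omega_1(L_0)=0$, we have $\omega_1(L)=\omega_1[L_0,L]+\omega_1(\Lambda)$. By Proposition \ref{P1},
\[
\omega_1[L_0,L]=2\Big\langle\int\nabla k_t\cdot\xi\,d\mu_t\Big\rangle\le-cI_4+C\Theta .
\]
Since $\cN[b_1]=O(w^4)$, formula \eqref{pair} gives $\omega_1(\bar J)=\frac18(\av{M_t}\cdot\partial_q^2)^2\cN[b_1](0)$. This is the expectation of the quartic Taylor term of $\cN[b_1]$ at a centered Gaussian vector with covariance $\av{M_t}$. Hence $\omega_1(\bar J)\le0$, and
\[
\omega_1(\Lambda)\le C(I_2+\Theta)E\le C(I_4^{5/4}+\Theta).
\]
This proves \eqref{om1} if $I_4\le i_0$, where $i_0>0$ is independent of $R$.

Now let $I_4>i_0$. Put $I=\iint w(q-q')^4\,d\bar\mu\,d\bar\mu$ and choose $q_*$ with $\int w(q-q_*)^4d\bar\mu\le I$. Then $|L-L_{q_*}|_1\le CI^{1/4}$, and so $|L_0-L_{q_*}|_1\le CI^{1/4}$. It follows that $w(q_*)\le CI^{1/4}$ and $I_4\le CI$. For $L'=\int L_q\,d\bar\mu$ we conclude that
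\[
\omega_1(L')=\tfrac12\iint\cN[b_1](q-q')\,d\bar\mu\,d\bar\mu\le-c\,i_0 .
\]
As $I_4\le C$, it suffices to show that for each $\eta>0$ and all large $R$
\begin{equation}\label{gauge}
|L-L'|_1\le\eta+C_R\Theta^{1/2}.
\end{equation}
The $z$-component of $L'$ is $(1+\Theta/2)\Id$. For a mode $Y_{\alpha,\beta}$ with half-integer $\beta$ of either sign put
\[
a_j=\Big\langle e^{-2ijt}\int e^{i\alpha s+i(\beta+2j-1)\theta}\,d\mu_t\Big\rangle,\qquad |a_j|\le2 .
\]
By \eqref{modes}, as long as $|\beta+2j|\le R$,
\[
2\av{e^{-(2j+1)it}\,Y_{\alpha,\beta+2j}(Le_t)}=(\lambda+\beta+2j)a_j+(\lambda-\beta-2j)a_{j+1}+O_R(\Theta^{1/2}).
\]
For $j\ge1$ the left side vanishes, because $L$ is linear. Hence
\[
|a_1|\le2\prod_{j=1}^{l}\frac{|\beta+2j-\lambda|}{|\beta+2j+\lambda|}+C_R\Theta^{1/2}
\]
whenever $|\beta|+2l\le R$. The denominators do not vanish and the factors are $1-1/j+O(j^{-2})$, so the product tends to zero as $l\to\infty$. The case $j=0$ gives
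\[
2\av{e^{-it}Y_{\alpha,\beta}((L-L')e_t)}=(\lambda-\beta)a_1+O_R(\Theta^{1/2}).
\]
The other Fourier coefficient is handled by the conjugate mode. This proves \eqref{gauge} and \eqref{om1}. We now fix $R$.

\smallskip
\emph{Step 3: the area.} Write $\varrho=1+\ell+d$ with $\ell=h_t^\eps(\Lambda e_t)/N$. Since $z\circ\Lambda=0$, we have $|\ell|\le C\eps|\Lambda|_1$ and $|\omega^\eps(\Lambda)|\le C\eps|\Lambda|_1^2$. Moreover $2\av{N^{-2}\ell}=\omega^\eps[L_0,\Lambda]$ and $\omega^\eps(L_0)=1$. By \eqref{def1},
\[
d=\frac1N\int\big(N_q(\xi)-\nabla h_t^\eps\cdot\xi\big)d\mu_t\ \ge\ c\int|\xi-e_t|^2d\mu_t-C\eps\int w^4d\mu_t .
\]
For small $\delta$ we have $|d|\le\frac18$, so $2d-8d^2\ge\min(d,3d)$. Using $\varrho^{-2}\le1-2(\varrho-1)+4(\varrho-1)^2$ and \eqref{Lam} we find
\begin{align*}
\cA^{F_*}(L)\ \ge\ 2-\av{N^{-2}\varrho^{-2}}
&\ge\ 1+\omega^\eps[L_0,\Lambda]+\av{N^{-2}(2d-8d^2-8\ell^2)}\\
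&\ge\ \omega^\eps(L)+c\Theta-C\eps(I_4+\Theta).
\end{align*}
Together with \eqref{om1} this gives $0\ge\cA^{F_*}(L)-\omega(L)\ge c\Theta+c\delta I_4$ for $\eps\ll\delta\ll1$. So $I_4=0$ and $L=L_0$.
\end{proof}

From now on $R,\delta,\eps$ are fixed, and constants may depend on them.

\subsection{Smoothing the norm}

We replace $F_*$ by a Minkowski metric. In doing so we can prescribe how fast the calibration defect grows near each plane of $K$.

\begin{proposition}\label{smooth}
There is a constant $C_0$ with the following property. For every smooth, positive, $2\pi$-periodic function $m(s)$ there are a reversible Minkowski metric $F_0$ and numbers $\kappa,\tau_0>0$ such that $\omega\le\cA^{F_0}$, with equality exactly on $K$, and
\begin{equation}\label{stiff}
C_0^{-1}\kappa\,m(s)\dist(L,K)^2\ \le\ \cA^{F_0}(L)-\omega(L)\ \le\ C_0\,\kappa\,m(s)\dist(L,K)^2
\end{equation}
whenever $z\circ L=\Id$ and $|L-L_{(s,\theta)}|<\tau_0$.
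\end{proposition}

\begin{proof}
For $p=g_qL_0e_t/N(t)\in U$ let $h_p=h_t\circ g_q^{-1}$. We identify covectors with vectors and put $n_p=h_p/|h_p|$. By \eqref{def2}, $(h_p-h_{p'})(p-p')$ is at least a constant times the squared distance of the parameters of $p$ and $p'$. So $U$ is a compact embedded $3$-manifold, $h_p$ is smooth on it, and
\begin{equation}\label{expose}
h_p(p)=1,\qquad h_p(p')\le1-c|p-p'|^2\quad\text{for }p,p'\in U .
\end{equation}
Let $\rho(p)=1/(\kappa m(s))$, with $\kappa$ large depending on $m$, and let $\bar\rho=\max\rho$. Define
\[
\varphi(\xi)=\max_{p'\in U}\big[\xi(p')+\rho(p')\big(|\xi|-\xi(n_{p'})\big)\big].
\]
This function is even and $1$-homogeneous, and $\varphi-(\min\rho)|\cdot|$ is convex. For $\xi=h_p$ the maximum is attained only at $p'=p$, and it is nondegenerate by \eqref{expose}. Hence $\varphi$ is smooth near $h_p$, with $\varphi(h_p)=1$ and $d\varphi(h_p)=p$.

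Let $\nu$ be orthogonal to $p$ and $T_pU$, with $|\nu|\le c_0$ small. Then $(h_p+\nu)(p')\le1-\frac c2|p-p'|^2$, and $|h_p+\nu|-(h_p+\nu)(n_{p'})\le C(|\nu|^2+|p-p'|^2)$. Therefore
\begin{equation}\label{phi}
\varphi(h_p+\nu)\le1+C\bar\rho|\nu|^2,\qquad\text{and}\qquad \varphi(h_p+\nu)\le1+C\rho(p)|\nu|^2\ \text{ for small }\nu .
\end{equation}
The constant $C$ does not depend on $m$, although the meaning of ``small'' does.

Mollify $\varphi$ by averaging over rotations close to the identity. Patch the result with $\varphi$ by an even, $0$-homogeneous cut-off function that equals one near $\{h_p\}$ and is supported where $\varphi$ is smooth. If the mollification is fine enough, we obtain a smooth norm with positive definite tangential Hessian. It agrees with $\varphi$ near $\{h_p\}$ and still satisfies \eqref{phi}. Let $F_0$ be its dual norm. This is a reversible Minkowski metric with $F_0(p)=1$ and $dF_0(p)=h_p$, and we may arrange that $F_0\to F_*$ as $\bar\rho\to0$. By \eqref{first} and invariance, $\cA^{F_0}-\omega$ vanishes on $K$ together with its differential.

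Near the cone over $U$ write $y=l(p+\nu)$, with $l>0$ and $\nu$ as above, and set
\[
F^M(y)=h_p(y)+\tfrac M2\,l|\nu|^2 .
\]
This function is smooth and has the same $1$-jet along $U$ as $F_0$. Let $\Lambda$ satisfy $z\circ\Lambda=0$ and be orthogonal to $T_{L_q}K$. By Lemma \ref{div}, the components of $\Lambda e_t$ normal to the cone have mean square at least $c|\Lambda|^2$. So the Hessian of $\cA^{F^M}-\omega$ at $L_q$ in the direction $\Lambda$ is at least $(cM-C)|\Lambda|^2$. Fix $M$ so large that this is positive. Then $\cA^{F^M}>\omega$ on $\mathcal O\setminus K$ for some neighborhood $\mathcal O$ of $K$.

If $M|\nu|\le c_0$ and $M\bar\rho$ is small, \eqref{phi} gives
\begin{equation}\label{FM}
F_0(p+\nu)\ \ge\ \frac{(h_p+M\nu)(p+\nu)}{1+C\bar\rho M^2|\nu|^2}\ \ge\ F^M(p+\nu).
\end{equation}
After shrinking $\mathcal O$, independently of $m$ and $\kappa$, we thus have $\cA^{F_0}>\omega$ on $\mathcal O\setminus K$ for all small $\bar\rho$. Outside $\mathcal O$ the same holds by Proposition \ref{ineq} and compactness.

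The second estimate in \eqref{phi} shows in the same way that $F_0\ge F^{c/\rho(p)}$ near $p$. So the Hessian of $\cA^{F_0}-\omega$ at $L_q$ in the direction $\Lambda$ is at least $c|\Lambda|^2/\rho$. On the other hand, $\varphi(\xi)\ge\xi(p)+\rho(p)(|\xi|-\xi(n_p))$ with equality at $h_p$. This gives $D^2F_0(p)\le C/\rho(p)$, so the Hessian is at most $C|\Lambda|^2/\rho$. Taylor's formula proves \eqref{stiff}.
\end{proof}

\section{Stability of the singularity}\label{s3}

\subsection{Uniqueness and compactness}

Let $F_0$ be as in Proposition \ref{smooth}. The \emph{excess} of an integral current $T$ is
\[
\cE(T)=\area^{F_0}(T)-T(\omega).
\]
It is the total mass of a nonnegative measure on $T$, which we also call $\cE$.

\begin{proof}[Proof of Theorem \ref{calib}]
Only the last statement remains. The disk $\Sigma_1$ is calibrated by $\omega$, so it is minimizing. Any other minimizer $T$ has zero excess. Thus its oriented tangent plane at almost every point $x$ is $L_{q(x)}$ for some $q(x)\in\T$.

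Let $r,\vartheta$ be the polar coordinates of $z(x)$. The form $dA=r\,dr\wedge d\vartheta$ is positive on $T$. Call an integral over $T$ \emph{fixed} if it has the same value as for $\Sigma_1$. Integrals of exact forms are fixed. So are the integrals $\int f(z)\,dA$, since $z_\#T$ is twice the unit disk.

By \eqref{modes} we have $d(\bar z\,Y_{0,2}\,d\bar z)=\frac32\bar ze^{i\theta(x)}dz\wedge d\bar z$ on $T$. So $\int\bar ze^{i\theta(x)}dA$ is fixed, which means that it equals $\int|z|\,dA$. Hence $e^{i\theta(x)}=e^{i\vartheta}$ almost everywhere.

Let $Y=Y_{\alpha,\beta}$ be a coordinate of $V$, and put $\chi=e^{i\alpha s(x)+i\beta\theta(x)}$. On $T$ we now have $dY=\chi\,(\lambda\,dr+i\beta r\,d\vartheta)$, and therefore
\[
d(r^2\bar Y\,dY)=2i\beta\,(r\bar Y\chi+r^2)\,dA,\qquad
d(|Y|^2r^2d\vartheta)=2\big(|Y|^2+\re(\lambda r\bar Y\chi)\big)dA .
\]
As $\beta\ne0$, the integrals of $r\bar Y\chi$ and $|Y|^2$ are fixed. Hence so is $\int|Y-r\chi|^2dA$, which is zero. This shows that $x=r\,g_{q(x)}X(0)$ almost everywhere.

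So $T$ lies in the three-dimensional cone swept out by the dilates of $\Sigma$, and is tangent to them. On this cone the function $\Psi=e^{i(s(x)-\log r)}$ is smooth away from the origin. It is constant on each dilate, and it equals $1$ exactly on $\Sigma$. Stokes' theorem for $|\Psi-1|^2r^2d\vartheta$, cut off near the origin, gives $\int|\Psi-1|^2dA=0$. Thus $T$ is supported in the graph $\Sigma$, and $T=\Sigma_1$ by the constancy theorem.
\end{proof}

To apply the regularity theory for currents we need ellipticity. Burago and Ivanov \cite{BI} proved that for every norm $F$ and every oriented $2$-plane $P$ there is a constant $2$-form $\omega_P\le\cA^F$ with equality on $P$. They remark that uniform convexity then gives ellipticity; here is the argument.

Let $F_P(y)=\max\{dF(v)y:v\in P,\ F(v)=1\}$. The norm $F'=\frac12(F+F_P)$ equals $F$ on $P$, and $F-F'\ge c\dist(\cdot,P)^2$ on the unit sphere. The form $\omega_P$ for $F'$ thus satisfies $\cA^F(Q)-\omega_P(Q)\ge c|Q-P|^2$ for unit simple $2$-vectors $Q$. So $\cA^F$ is an elliptic integrand, uniformly for $F$ near $F_0$.

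We use the following standard consequence of the $\eps$-regularity theorems for elliptic integrands; see \cite{Al} and \cite[5.3]{Fe} for the interior, and \cite{Ha,DS} for the boundary. Let uniformly elliptic integrands converge in $C^4$. Let minimizing currents $T_j$ for them converge weakly to $T$, together with their energies, and let their boundaries be curves of multiplicity one converging in $C^2$. Then the supports converge in Hausdorff distance. Near any point where $T$ is a smooth surface of multiplicity one, the $T_j$ are eventually surfaces of multiplicity one. They converge in $C^1$ up to the boundary and, by Schauder theory, in $C^{2,1/2}$ in the interior.

\begin{lemma}\label{compact}
For every $\tau>0$ there is $\eta>0$ such that the following holds. Let $\|F-F_0\|\le\eta$, let $\Gamma$ be $\eta$-close to $\Gamma_0$ in $C^2$, and let $T$ be $\area^F$-minimizing with $\partial T=\Gamma$. Then $\cE(T)\le\tau$, and the support of $T$ is $\tau$-close to $\Sigma_1$. The part of $T$ in $\{|z|>e^{-8}\}$ is the graph of a map $v$, defined on a domain in the double cover, with $z\circ v=z$. This map is $\tau$-close to $X$ in $C^1$ up to the boundary, and in $C^{2,1/2}$ on $\{-7\le s\le-1\}$.
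\end{lemma}

\begin{proof}
Take a sequence with $\eta\to0$. The masses are bounded, and so are the supports, by the lower density bound for minimizers. A subsequence converges to a current with boundary $\Gamma_0$. By lower semicontinuity and comparison with $\Sigma_1$, the limit minimizes $\area^{F_0}$ and the areas converge. By Theorem \ref{calib} the limit is $\Sigma_1$. Now apply the result quoted above.
\end{proof}

\subsection{Decay of the excess}

The translates and dilates of $\Sigma$ are calibrated as well. For $a\in V$ near $0$ and $l$ near $1$ they are parametrized over our annuli by
\[
X_{a,l}(z)=a+l\,X\big((z-z(a))/l\big).
\]
Write $A_\sigma=\{\sigma<s<-1\}$ for $\sigma\in[-7,-2]$.

\begin{lemma}[Rigidity]\label{korn}
If $v$ satisfies $z\circ v=z$ and is $\tau$-close to $X$ in $C^1(A_\sigma)$, with $\tau$ small, then there is a pair $(a,l)$ within $C\tau$ of $(0,1)$ such that
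\[
\|v-X_{a,l}\|_{H^1(A_\sigma)}\le C\|\dist(\nabla v,K)\|_{L^2(A_\sigma)} .
\]
The constant depends only on $\Sigma$.
\end{lemma}

\begin{proof}
We first prove the linearized estimate. Let $z\circ\phi=0$, and denote flat derivatives of $X$ by subscripts. Write $\nabla\phi=f^1\nabla X_1+f^2\nabla X_2+e$, with $e$ orthogonal to $T_{L_q}K$. Taking the curl gives
\[
-\partial_2f^1\,X_{11}+(\partial_1f^1-\partial_2f^2)\,X_{12}+\partial_1f^2\,X_{22}=-\operatorname{curl}e .
\]
The vectors $X_{11},X_{12},X_{22}$ are linearly independent at every point. So their three coefficients are bounded in $H^{-1}$ by $C\|e\|_{L^2}$. Hence all second derivatives of $f$ are bounded in $H^{-2}$ by the same quantity.

The three coefficients vanish exactly for $f=h+cz$ with $h\in\R^2$ and $c\in\R$. By Ne\v cas' inequality $\|f\|_{L^2}\le C(\|\nabla^2f\|_{H^{-2}}+\|f\|_{H^{-2}})$, see \cite{Ne}, and compactness, $f$ is within $C\|e\|_{L^2}$ of such a function in $L^2$. The maps $\phi$ with $e=0$ and $f=h+cz$ form the tangent space $\mathcal Z$ of the family $X_{a,l}$ at $(0,1)$. Poincar\'e's inequality now gives $\dist_{H^1}(\phi,\mathcal Z)\le C\|e\|_{L^2}$.

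Choose $(a,l)$ near $(0,1)$ minimizing the $L^2$ norm of $\phi=v-X_{a,l}$. Then $\phi$ is orthogonal to $\mathcal Z$ up to an error $C\tau\|\phi\|_{L^2}$. Since $\nabla X_{a,l}\in K$, we also have $|e|\le\dist(\nabla v,K)+C\tau|\nabla\phi|$. Both errors can be absorbed.
\end{proof}

We now use the freedom in Proposition \ref{smooth}.

\begin{proposition}\label{decay}
There is a constant $C_1$ such that the following holds for every $\gamma\ge1$. Let $F_0$ correspond to a function $m$ with $m(s)=e^{\gamma s}$ on $[-5,0]$. If $\tau$ is small enough, depending on $F_0$, and $T$ is as in Lemma \ref{compact}, then
\[
\cE\big(T\rs\{|z|<e^{-3}\}\big)\le\frac{C_1}{\gamma}\,\cE(T)+C(F_0)\,\|F-F_0\| .
\]
\end{proposition}

\begin{proof}
Fix $\sigma\in[-3,-2]$, and let $\phi=v-X_{a,l}$ be given by Lemma \ref{korn} on $A_\sigma$. By the lower bound in \eqref{stiff},
\[
\|\phi\|_{H^1(A_\sigma)}^2\le\frac C\kappa\int_{A_\sigma}e^{-\gamma s}\,d\cE .
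\]
Reflect $\phi$ across $s=\sigma$ and cut it off. This gives a map $\tilde\phi$ on $\{\sigma-1\le s\le\sigma\}$ that equals $\phi$ at $s=\sigma$ and vanishes at $s=\sigma-1$. It satisfies $\|\tilde\phi\|_{H^1}\le C\|\phi\|_{H^1}$ and $\|\tilde\phi\|_{C^1}\le C\tau$.

Let $T'$ consist of the graph of $X_{a,l}+\tilde\phi$ and the part of $a+l\Sigma$ over $|z|\le e^{\sigma-1}$. It has the same boundary as $T_\sigma=T\rs\{|z|<e^\sigma\}$. The inner part of $T'$ has no excess. On the graph we have $m\le e^{\gamma\sigma}$, so the upper bound in \eqref{stiff} gives $\cE(T')\le C\kappa e^{\gamma\sigma}\|\phi\|_{H^1}^2$.

The current $T_\sigma$ minimizes $\area^F$, the masses are bounded, and $T_\sigma(\omega)=T'(\omega)$. Therefore
\[
\cE(T_{-3})\le\cE(T_\sigma)\le C\int_{A_\sigma}e^{\gamma(\sigma-s)}\,d\cE+C(F_0)\|F-F_0\| .
\]
The first constant depends only on $\Sigma$ and $C_0$. Integrate over $\sigma\in[-3,-2]$.
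\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\gamma\ge4e^{4\pi}C_1$ and a corresponding metric $F_0$. Then fix a small $\tau$, and $\eta$ as in Lemma \ref{compact}. Call a pair $(T,F)$ \emph{good} if $T$ is $\area^F$-minimizing, $\partial T$ is $\eta$-close to $\Gamma_0$ in $C^2$, and
\[
\cE(T)\le E_0,\qquad \|F-F_0\|\le\eps_0 .
\]
The numbers $E_0$ and $\eps_0\le\eta$ will be chosen in this order.

Given a good pair, take $(a,l)$ from Lemma \ref{korn} on $A_{-7}$. Let $T^+$ be the image of $T\rs\{|z-z(a)|<le^{-2\pi}\}$ under $x\mapsto e^{2\pi}(x-a)/l$. It minimizes the area of $F^+(x,y)=F(a+le^{-2\pi}x,y)$, and $\|F^+-F_0\|\le\|F-F_0\|$.

By \eqref{stiff}, $\|v-X_{a,l}\|_{H^1}\le C(F_0)E_0^{1/2}$. Interpolating with the $C^{2,1/2}$ bound, we see that $v-X_{a,l}$ is as small as we please in $C^2$ when $E_0$ is small. Since $e^{2\pi}\Sigma=\Sigma$, we can therefore fix $E_0$ so that $\partial T^+$ is $\eta$-close to $\Gamma_0$. By Proposition \ref{decay},
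\[
\cE(T^+)\le\tfrac12E_0+C(F_0)\eps_0\le E_0
\]
for small $\eps_0$. So $(T^+,F^+)$ is good. After decreasing $\eps_0$ once more, Lemma \ref{compact} shows that every minimizer in Theorem \ref{main}\,(i) forms a good pair with $F$. We can thus iterate.

We obtain nested pieces of $T$ that shrink to a point $x_0$. After rescaling, each piece is $\tau$-close to $\Sigma_1$, and $x_0$ lies within $C\tau$ of the origin. So the support $S$ of $T$ is, away from $x_0$, a $C^1$ surface of multiplicity one that is smooth in the interior. All its tangent planes are close to $K$.

By \eqref{modes}, the Jacobian of $\zeta$ on every $L_q$ equals $\frac12$. Hence $\zeta$ is an orientation preserving local diffeomorphism on $S\setminus\{x_0\}$. Also $\zeta_\#T$ is the domain $\Omega$ bounded by $\zeta(\Gamma)$, with multiplicity one. It follows that $\zeta$ is injective on $S$. Thus $S$ is the graph of a continuous map on $\bar\Omega$ with bounded gradient away from one point, that is, a Lipschitz graph.

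Every blow-up of $S$ at $x_0$ is an entire graph over the $\zeta$-plane. Over $|\zeta|\le1$ it is $C\tau$-close to a dilate of $\Sigma$. The $(1,\frac12)$-component of such a dilate is $e^{ic}|\zeta|^i\zeta$ with $c\in\R$. These functions have a fixed positive distance from all $1$-homogeneous functions. For small $\tau$ no blow-up is a cone. This proves (i).

The graph $S$ has a parametrization in $\cC(\Gamma)$. Conversely, each bounded $Z\in\cC(\Gamma)$ induces an integral current with boundary $\pm\Gamma$ whose area is at most $\area^F(Z)$. Unbounded maps can be truncated with an arbitrarily small change of area. So the two infima agree.

Let $Z$ be a continuous, conformally parametrized minimizer. Its current is minimizing and has no cancellation, so it is a graph $S$ as in (i), and $S\subset Z(\bar B)$. By the area formula, $Z(u)\in S$ for almost every $u$ at which $\nabla Z$ has rank two. By conformality, $\nabla Z=0$ at almost all other points. Hence $\dist(Z,S)$ has vanishing gradient and zero boundary values, and $Z(\bar B)=S$.

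If $Z$ were a branched immersion, then at a preimage $u_0$ of $x_0$ we would have
\[
Z(u)=x_0+\re\big(A(u-u_0)^k\big)+o(|u-u_0|^k)
\]
with $\re A$ and $\im A$ linearly independent. Every blow-up of $S$ would contain a plane. Being a graph, it would equal that plane, which contradicts (i).
\end{proof}

\section{Proof of Propositions \ref{P1} and \ref{P2}}\label{s4}

\subsection{The flat cone}\label{s41}

Call $(b,k)$ a \emph{pair} if $b$ is smooth and odd, $k_t\in\mathscr H$ is a smooth family with $k_{t+\pi}=-k_t$, and $2\av{e_tk_t}=H[b]$. Pairs form a vector space. A pair defined only on a symmetric set of angles can be cut off with an even function $\chi(\theta)$, by passing to
\[
\big(\chi b,\ \chi k_t+e_t\cdot(H[\chi b]-\chi H[b])\big).
\]
We write $Dk$ for $D_tk_t$. If $k_t=r\kappa(\theta,t)$, then
\begin{equation}\label{Dk}
Dk=\kappa\cos\phi-\kappa_\theta\sin\phi,\qquad \phi=\theta-t .
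\end{equation}

\begin{proof}[Proof of Proposition \ref{P1}]
\emph{Step 1: near the axis $\theta=0$.} Let $b=A\theta^5-\theta(1-\cos s)^2$. By \eqref{HN}, for small $\theta$,
\[
\cN[b]\le-(1-\cos s)^2+C\theta^2(1-\cos s)-9A\theta^4 .
\]
For large $A$ this is at most $-cw^4$. Put $H_0=H^1[b]+iH^2[b]$, which is $O(w^4)$. We look for $k$ in the form $k_t=\re\sum_{j=0}^6e^{-(2j+1)it}H_j$, with $H_j$ in the complexification of $\mathscr H$. Then $(b,k)$ is a pair, and with $H_7=0$
\[
Dk=\tfrac12\cN[b]+\re\sum_{j=1}^7e^{-2ijt}G_j,\qquad G_j=\bar\partial H_{j-1}+\partial H_j .
\]

Let $P_0$ be the Taylor polynomial of degree five of $H_0$, in the variables $z-1$ and $\bar z-1$. Solve $\partial P_j=-\bar\partial P_{j-1}$ by integrating monomials. Each step lowers the degree in $\bar z$, so $P_6=0$. For $j\ge1$ choose $H_j$ equal to $P_j$ near $q=0$. Then $H_j=O(w^4)$ and $G_j=O(w^5)$.

Next write $z=x+iy$. For $1\le j\le6$ add to $H_j$ the function
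\[
g_j(x)+iy\,g_j'(x),\qquad g_j(x)=-\int_0^xG_j|_{\theta=0}\,dx' .
\]
It is homogeneous under $z\mapsto e^{2\pi}z$, and its gradient is $O(w^5)$. On the axis its $\partial$-derivative is $-G_j$ and its $\bar\partial$-derivative is zero. The new $G_j$ are thus $O(w^5)$ and vanish on the axis, so $|G_j|\le C|\theta|w^4$.

After a cut-off we have a pair supported in $|\theta|<1$ and a number $\theta_0\in(0,1)$, such that $\nabla k=O(w^3)$ and $Dk\le-cw^4$ for $|\theta|\le\theta_0$.

\smallskip
\emph{Step 2: up to $|\theta|=2.9$.} On $[\theta_0/4,3]\subset(0,\pi)$ take $b=e^{\mu\theta}/\mu$ with $\mu$ large, so that $H[b]=re^{\mu\theta}\mathbf c$ with $\mathbf c=(1,1/\mu)$. Write $\sin\phi-\frac2\mu\cos\phi=e_t\cdot\mathbf a(\theta)$. Then $\mathbf a\cdot\mathbf c=\sin\theta+O(1/\mu)>0$. So the matrix
\[
S=\frac{\mathbf c\otimes\mathbf c}{\mathbf a\cdot\mathbf c}+\mathbf a^\perp\otimes\mathbf a^\perp
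\]
is positive definite, and $S\mathbf a=\mathbf c$. The positive function $f=(\det S)^{-1/2}(e_t\cdot S^{-1}e_t)^{-2}$ satisfies $2\av{f\,e_t\otimes e_t}=S$, as one sees from the second moments of an ellipse. Hence
\[
k_t=re^{\mu\theta}f\,\big(\sin\phi-\tfrac2\mu\cos\phi\big)
\]
satisfies $2\av{e_tk_t}=H[b]$. With $\mu'=\mu+f_\theta/f=\mu+O(1)$, formula \eqref{Dk} gives
\[
Dk=e^{\mu\theta}f\Big(-\frac2\mu-\mu'\sin^2\phi+\frac{2\mu'}\mu\sin\phi\cos\phi\Big)\le e^{\mu\theta}f\Big(-\frac2\mu+\frac{\mu'}{\mu^2}\Big)\le-\frac{c}{\mu}e^{\mu\theta}.
\]
Extend to negative angles by $b(-\theta)=-b(\theta)$ and $k_t(s,-\theta)=k_{-t}(s,\theta)$. Multiply by $e^{-\mu\theta_0/2}$. Then cut off with a function that equals one for $\theta_0/3\le|\theta|\le2.9$ and is supported in $\theta_0/4<|\theta|<3$.

As $\mu\to\infty$, the resulting $Dk$ tends to $0$ on $|\theta|\le\theta_0/3$ and to $-\infty$ on $\theta_0\le|\theta|\le2.9$. It is negative in between. Adding the pair from Step 1, we obtain a pair $(b',k')$ supported in $|\theta|<3$, with $\nabla k'=O(w^3)$ and $Dk'\le-cw^4$ for $|\theta|\le2.9$.

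\smallskip
\emph{Step 3: the rest of the cone.} Let $b(\theta)=\sin\theta$ on $[-\frac\pi2,\frac\pi2]$, let $b=1$ on $[\frac\pi2,\frac{3\pi}2]$, and let $b(\theta+2\pi)=-b(\theta)$. For $k_t=e_t\cdot H[b]$ and $0\le\theta\le2\pi$, the function $Dk$ equals
\[
1,\qquad \sin t\cos(\theta-t)\le\tfrac12(1+\sin\theta),\qquad -1
\]
on the three successive pieces, and negative angles are symmetric. Thus $Dk\le1$ everywhere, and $Dk<\frac23$ for $2.9\le|\theta|\le2\pi$.

The function $b$ is $C^1$ and piecewise smooth, and $Dk$ is affine in $b_{\theta\theta}$. Hence these bounds persist, up to an arbitrarily small error, if we mollify $b$ with an even kernel. We normalize the result to equal $\sin\theta$ for $|\theta|\le1$, and call the resulting pair $(b'',k'')$. Now put
\[
(b,k)=(b',k')-(b',k')(\,\cdot+(0,2\pi))+A'\big[(b'',k'')-(\sin\theta,\ e_t\cdot z)\big].
\]
The second term vanishes for $|\theta|\le2.9$, and the bracket vanishes for $|\theta|\le1$. Choose first $A'$ large and then the mollification fine. We get $\nabla k=O(w^3)$ and $Dk\le-cw^4$ on all of $\T$.

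\smallskip
\emph{Step 4: truncation.} Apart from the term $A'(\sin\theta,e_t\cdot z)$, this pair changes sign under $\theta\mapsto\theta+2\pi$. So it contains only modes with half-integer $\beta$. Approximate it in $C^6$ by finite sums of such modes, keeping the $6$-jets at $q=0$ and the symmetries. Restore the identity $2\av{e_tk_t}=H[b]$ by adding $e_t\cdot(H[b]-2\av{e_tk_t})$ to $k_t$. Altogether $\nabla k$ changes by an arbitrarily small multiple of $w^4$.
\end{proof}

\subsection{The non-Riemannian perturbation}

\begin{proof}[Proof of Proposition \ref{P2}]
We prescribe the $4$-jet of $h_t$ at $q=0$, working in the coordinates $q=(s,\theta)$. In these coordinates
\[
\psi_t(q):=N_q^*(\nabla h_t(q))=e^{-s}N_0^*(dh_t(q)).
\]

\emph{Step 1: the jets.} Let $v=e_t/N(t)$ run through the unit circle of $N_0$. Use the parameter $\tau$ with $d\tau=N^{-2}dt$, denote $d/d\tau$ by a prime, and put $dp=d\tau/2\pi$. Then $v\wedge v'=1$ and $v''=-\kappa v$ with $\kappa>0$. Let $x$ be the first component of $v$.

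Write $q=Pv+Qv'$, where $P(q)=q\wedge v'$ and $Q(q)=v\wedge q$. Then $P=dN_0(v)$ and $Q'=-P$. Integration by parts gives $2\int v\,P(q)\,dp=q$. For small covectors $\xi$,
\[
N_0^*(P+\xi)=1+\xi(v)+\frac{\xi(v')^2}{2\kappa}+O(|\xi|^3).
\]
Consider the polynomial
\[
h=P(e_1)+P(q)+\tfrac12B_2(q,q)+\tfrac16B_3(q,q,q)+\tfrac1{24}B_4(q,q,q,q)
\]
with symmetric forms $B_j$ depending on $v$. We require that
\begin{equation}\label{psi}
\psi=1-\tfrac12S(q)+T(q)+O(|q|^4),
\end{equation}
where the quadratic form $S$ and the cubic form $T$ do not depend on $v$. This means that
\begin{equation}\label{B23}
B_2(v,q)=s,\qquad B_3(v,q,q)=s^2-S(q)-B_2(q,v')^2/\kappa,
\end{equation}
and that $B_4(v,q,q,q)-6T(q)$ is a given function of the lower jets. The components $p_j=B_j(v',\dots,v')$, $j=2,3,4$, remain free. We take $p_2,p_4$ odd and $p_3$ even in $v$, so that $h$ is odd in $v$.

Let $H=2\int vh\,dp=2\av{N^{-3}e_th}$. There is a polynomial $b$ of degree five with $b(0)=0$ and $H=H[b]+O(|q|^5)$ exactly if $\operatorname{div}_q(e^{-2s}H)=O(|q|^4)$, that is, if
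\[
\int(\partial_vh-2xh)\,dp=O(|q|^4).
\]
The terms of order zero and one vanish automatically. The term of order three vanishes for a unique choice of $T$. The term of order two vanishes exactly if
\begin{equation}\label{S}
S(q)=s^2-\int\Big[2x\,(xP^2+2x'PQ+p_2Q^2)+\frac{(x'P+p_2Q)^2}{\kappa}\Big]dp .
\end{equation}

\emph{Step 2: making $S$ positive.} Summing over $q=e_1,e_2$ turns $P^2$, $PQ$, $Q^2$ into $|v'|^2$, $-v\cdot v'$, $|v|^2$. The vector $xv'-x'v$ is constant and of length one, and it is orthogonal to $(xv)'$ in the mean. Hence
\[
\int(2x^2|v'|^2-2xx'\,v\cdot v')\,dp=1 .
\]
Completing the square in \eqref{S}, we obtain
\begin{equation}\label{trS}
\tr S=\int\Big[\kappa|v|^2x^2-\frac{x'^2}{\kappa|v|^2}\Big]dp-\int\frac{|v|^2}\kappa(p_2-p_2^*)^2dp,\qquad
p_2^*=x'\,\frac{v\cdot v'}{|v|^2}-\kappa x .
\end{equation}
Let a dot denote $d/dt$. Then $\kappa|v|^2=N^2(1+\eps\ddot u+\eps^2\dot u^2)$ and $x'=-N(\sin t+\eps\dot u\cos t)$. So the first integral in \eqref{trS} equals
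\[
c_\eps^{-2}\Big\langle e^{-2\eps u}\Big[(1+\eps\ddot u+\eps^2\dot u^2)\cos^2t-\frac{(\sin t+\eps\dot u\cos t)^2}{1+\eps\ddot u+\eps^2\dot u^2}\Big]\Big\rangle=\eps^2g(u)+O(\eps^3),
\]
where, after integrating by parts,
\begin{equation}\label{gain}
g(u)=\big\langle\dot u^2(1+3\sin^2t)-\ddot u^2\sin^2t\big\rangle .
\end{equation}
On $[0,\pi]$ take $\dot u=t^{-1/2}f(\log t)$ with $f\in C_c^\infty(-\infty,0)$. Then
\[
\pi g(u)\ \ge\ \int_0^\pi(\dot u^2-t^2\ddot u^2)\,dt=\int\Big(\tfrac34f^2-\Big(\frac{df}{dy}\Big)^2\Big)dy .
\]
The right side is positive definite on a four-dimensional space of slowly varying functions $f$. We may therefore impose three linear conditions and keep $g(u)>0$. The first is $\int_0^\pi\dot u\,dt=0$, which makes $u$ periodic. The other two say that, for $p_2=p_2^*$, the trace-free part of $\partial_\eps S$ vanishes at $\eps=0$.

At $\eps=0$ the jets of $e_t\cdot z$ satisfy all our requirements, with $p_2=p_2^*=-\cos t$ and $S=T=0$. So with our choice of $u$, and with $p_2=p_2^*$, we have $S=O(\eps^2)$.

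At $\eps=0$ the derivative of $S$ with respect to $p_2$, in a direction $\tilde p$, is $2\av{\tilde p\,PQ\sin t}$. This maps the span of $\cos3t$ and $\sin3t$ onto the trace-free forms. By the implicit function theorem we can add to $p_2^*$ an element of this span, smooth in $\eps$ and of size $O(\eps^2)$, so that $S$ becomes a multiple of $|q|^2$. By \eqref{trS},
\[
S(q)=\big(\tfrac12\eps^2g(u)+O(\eps^3)\big)|q|^2 .
\]

\emph{Step 3: making $b$ odd.} We have $H=e_1+q+O(|q|^2)$, so the quadratic part of $b$ vanishes. Changing $p_3$ by $\tilde p$ changes the quartic part of $b$ by $\frac1{12}\int\tilde p\,Q^4dp$. For small $\eps$ this is an isomorphism from the span of $1,\cos2t,\sin2t,\cos4t,\sin4t$ onto the quartic forms. Start with the values of $p_3$ and $p_4$ for $e_t\cdot z$, and correct $p_3$ so that the quartic part of $b$ is zero. This does not affect $S$. Now $b$ is odd. All jets are smooth in $\eps$, and at $\eps=0$ they are those of $e_t\cdot z$ and $\sin\theta$.

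\smallskip
\emph{Step 4: globalization.} Realize the differences between these jets and their values at $\eps=0$ by elements of $W(R_1)$ and by $R_1$-profiles, using fixed linear right inverses of the jet maps. Adding $e_t\cdot z$ and $\sin\theta$ gives functions $h_t$ and profiles $b^\eps$. Set
\[
h_t^\eps=h_t+N^3e_t\cdot\big(H[b^\eps]-2\av{N^{-3}e_th_t}\big).
\]
The correction is $O(w^5)$, so the $4$-jet is unchanged, and the first two assertions of the proposition hold. The function $\psi_t$ for $h^\eps_t$ is smooth in all variables and equals $1$ for $\eps=0$. So the remainder in \eqref{psi} is $O(\eps w^4)$ on $\T$.

It remains to estimate $T$. The maximum defining $N_q^*(\nabla h_t^\eps)$ is attained in a direction $e_t+O(\eps)$. Hence $\psi_t=D_th_t^\eps/N(t-\theta)+O(\eps^2)$, together with all derivatives in $q$. Since $\av u=0$, it follows that
\[
\av{\psi_t}=\av{N^{-3}D_th^\eps_t}+O(\eps^2)=\tfrac12\cN[b^\eps]+O(\eps^2).
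\]
The function $\cN[b^\eps]$ is even, so $T=O(\eps^2)$. The term $O(\eps^2w^3)$ is thus absorbed by the quadratic and quartic terms, and $\psi_t\le1-c\eps^2w^2+C\eps w^4$.
\end{proof}

\end{document}
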